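\documentclass{elsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\begin{document}
\begin{frontmatter}
\title{The exact delay threshold for fast travelling fronts in the diffusive Nicholson's blowflies equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
\noindent We consider the equation $u_t=\Delta u-u+g(u(t-h,x))$ with $g(u)=pue^{-u}$. Let $h_0$ be the delay at which the positive equilibrium of $u'=-u+g(u(t-h))$ loses its linear stability. We prove that fast positive travelling fronts exist for every $h\le h_0$, and we find the exact maximal speed of fronts for $h$ slightly larger than $h_0$. The main step is a proof of H.~Smith's conjecture that, in Nicholson's equation, local stability implies global stability. We also show that both conclusions fail for some birth functions with negative Schwarzian, contrary to what had been conjectured.
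\end{abstract}
\end{frontmatter}

\section{Introduction}
This paper deals with travelling fronts of the equation
\begin{equation}\label{pde}
u_t(t,x)=\Delta u(t,x)-u(t,x)+g(u(t-h,x)),\qquad u\ge 0,
\end{equation}
mainly for Nicholson's birth function $g(u)=pue^{-u}$, and with the associated delay differential equation
\begin{equation}\label{dde}
x'(t)=-x(t)+g(x(t-h)).
\end{equation}
We work under the following hypothesis:
\begin{description}
\item[{\rm\bf(H)}] $g\in C^\infty(\R_+,\R_+)$ is positive on $(0,\infty)$, $g'$ is bounded, and $g$ has one critical point $x_M$ (maximum). Its only fixed points are $0$ and $K>0$, with $g'(0)>1$, $\Gamma:=-g'(K)>1$ and $g''(K)\ne0$.
\end{description}
For Nicholson's function, $K=\ln p$, $\Gamma=K-1$, and {\bf(H)} means $p>e^2$. (If $1<p\le e^2$, fronts exist for all delays \cite{TT}.) A {\it front} with speed $c$ is a positive solution $u=\phi(t+{\bf e}\cdot x/c)$, $\|{\bf e}\|=1$, with $\phi(-\infty)=0$ and $\phi(+\infty)=K$. Its profile solves
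\begin{equation}\label{twe}
\varepsilon x''(t)-x'(t)-x(t)+g(x(t-h))=0,\qquad \varepsilon=c^{-2},
\end{equation}
whose characteristic equation at $K$ is
\begin{equation}\label{char}
\varepsilon z^2-z-1-\Gamma e^{-zh}=0 .
\end{equation}
The equilibrium $K$ of (\ref{dde}) is exponentially stable for $h<h_0$ and unstable for $h>h_0$, where
$$h_0=h_0(\Gamma)=\arccos(-1/\Gamma)/\sqrt{\Gamma^2-1}.$$

Faria and Trofimchuk \cite{FT} obtained fronts for all large $c$ when $K$ is exponentially stable and globally attracting for (\ref{dde}), and $0$ is hyperbolic. If $g$ has negative Schwarzian $Sg=g'''/g'-\frac32(g''/g')^2$, global attractivity follows from the condition
\begin{equation}\label{gsc}
e^{-h}>\Gamma\ln\frac{\Gamma^2+\Gamma}{\Gamma^2+1}
\end{equation}
of Liz, Tkachenko and Trofimchuk \cite{LTT}. For large $\Gamma$, this gives roughly $h\Gamma<3/2$, while $h_0\Gamma\to\pi/2$. As $\Gamma\to1$, it allows delays of order $|\ln(\Gamma-1)|$ (order $(\Gamma-1)^{-1/8}$ was reached in \cite{LTT2}), while $h_0$ has order $(\Gamma-1)^{-1/2}$. Later work \cite{Ma,TT,TTT} went down to the minimal speed, under conditions which for large $c$ are more restrictive than (\ref{gsc}).

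Three conjectures describe what should happen in the remaining region. H.~Smith \cite{Sm} asked whether local stability of $K$ implies its global stability in Nicholson's equation. In \cite{LTT}, this was conjectured for all nonlinearities with negative Schwarzian, though doubts about $\Gamma\approx1$ were expressed in \cite{LTT2}. For the same class, it was conjectured in \cite{TT} that a front with a speed above the minimal one exists precisely when
\begin{equation}\label{one}
\mbox{Eq. (\ref{char}) has exactly one root with }\Re z>0 .
\end{equation}
Condition (\ref{one}) has the form $c\le c^*_{opt}$, and it holds for all $c$ if and only if $h\le h_0$, see \cite[Section 2]{TT}. To our knowledge, all three questions have remained open. The limit case $\Gamma=\infty$ of the first one is Wright's conjecture, proved with computer assistance in \cite{BCKN,BJ}; see also \cite{DHKT}.

Our main result is the following.
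\begin{thm}\label{T1}
Let $g(u)=pue^{-u}$, $p>e^2$. There are $c_0,\eta>0$, depending only on $p$, such that for $c\ge c_0$ and $0<h\le h_0+\eta$, Eq. (\ref{pde}) has a front with speed $c$ if and only if (\ref{one}) holds. In particular, fronts exist for all $h\le h_0$ and $c\ge c_0$, and the bound $h_0$ cannot be increased.
\end{thm}
It rests on the solution of Smith's problem.
\begin{thm}\label{T2}
Let $g(u)=pue^{-u}$, $p>e^2$ and $0<h\le h_0$. Then $K$ is stable and attracts every solution of (\ref{dde}) with a nontrivial non-negative initial function.
\end{thm}
The other two conjectures are false. Thus, in \cite[Corollary 2]{FT}, condition (\ref{gsc}) cannot be replaced by local stability.
\begin{thm}\label{T3}
For every sufficiently small $s>0$, the function
$$g(x)=\frac{x}{(1+s+s^2)x^2-(s+2s^2)x+s^2}$$
satisfies {\rm\bf(H)} and $Sg<0$, and has the following property. If $h<h_0$ is close enough to $h_0$, then (\ref{dde}) has a non-constant positive periodic solution, and (\ref{pde}) has no front with sufficiently large speed.
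\end{thm}
An analogous phenomenon for Clark's difference equation was found in \cite{JP}. We note one limitation of Theorem \ref{T1}: the speed $c_0$ is not explicit, and we add nothing to \cite{TT,TTT} about speeds below $c_0$.

Theorem \ref{T2} is proved by showing that the semiflow contracts areas. This strategy goes back to \cite{HO,RAS,LM}. For delay equations it has been developed in \cite{An,AR}, where the criteria use bounds on $g'$ alone. To reach $h_0$, we instead use the equation itself to remove the first order oscillations of $\ln|g'(x(t))|$. Section 2 contains the required linear estimate, and Theorem \ref{T2} is proved in Section 3. Theorems \ref{T1} and \ref{T3} are proved in Sections 4 and 5. All numerical inequalities below reduce to finitely many evaluations of elementary functions.

\section{Contraction of areas in scalar linear delay equations}
In this section the delay equals $1$, and $h\ge0$ is a damping coefficient. Define $\omega\in[\pi/2,\pi)$, $\nu\in(\pi,2\pi)$ and $a,m,\beta,\ell$ by
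$$h=-\omega\cot\omega,\quad a=\frac{\omega}{\sin\omega},\quad m=-\nu\cot\nu,\quad \beta=\frac{-\nu}{\sin\nu},\quad \beta e^m=ae^h=e^\ell .$$
The numbers $z_1=h+i\omega$ and $z_2=m+i\nu$ have moduli $a$ and $\beta$, and $z_je^{z_j}=(-1)^je^\ell$. Hence $dz_j/d\ell=z_j/(1+z_j)$, and $h,\omega,m,\nu$ increase with $\ell$. Since $\nu>\omega$, we have $\sigma:=h-m=\ln(\beta/a)>0$. Set
$$Z=1+h+\frac{\omega^2}{1+h},\qquad \rho=2\Re\frac{z_1}{1+z_1}=2-\frac2Z,\qquad X=0.12m+\frac3{2\rho}-1 .$$

\begin{lem}\label{const}
We have $\nu^2-\omega^2>17.5$ and $Z\le3+h+0.47/(1+h)$. Let $m_*\ge1/2$ satisfy either $m_*\ge h$ or $e^{m_*}(m_*^2+9\pi^2/4)^{1/2}\ge ae^h$. Then
$$\beta^2\le(1+m_*)^2+21.21,\qquad |X|\le\max\{0.101,\ 0.12m_*+0.01\}.$$
\end{lem}
\begin{pf}
The value $\nu=4.476$ gives $m>-1.08$ and $m+\ln\beta<0.449<\ln(\pi/2)$. So always $\nu>4.476$ and $m>-1.08$. Next, $d(\Im z_j)^2/d\ell=2\sin^2\arg(1+z_j)$ and $|1+m|<1+h$. Thus $\nu^2-\omega^2$ increases, and it exceeds $17.5$ at $h=0$. From $d\omega^2/dh=2\omega^2/(h+a^2)\le2$ we get $\omega^2\le\pi^2/4+2h$, and the bound for $Z$ follows. Note also that $Z\ge2\omega$ and
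$$X=0.12m+0.75/(Z-1)-0.25 .$$

If $m\le0$, then $\nu\le3\pi/2$. Hence $\beta^2<23.4$ and $\sigma<1.2$, while $Z\ge\pi$ gives $X<0.101$.

If $m>0$, then $\nu>3\pi/2$, so $m\le m_*$. As above, $\nu^2\le9\pi^2/4+2m$, which gives the bound for $\beta^2$. Moreover, $ae^h>3\pi/2$ forces $\omega>1.95$. Hence $X<0.12m+0.01$ and $\sigma\le\ln(\nu/\omega)<1.2$.

In both cases, $X\ge0.12(h-1.2)+0.75/(h+2.47)-0.25>-0.1$ by the inequality of arithmetic and geometric means. $\Box$
\end{pf}

Let $\Delta(s)=s+m+\beta e^{-s}$. If $\Delta(s)=0$ and $\Re s\ge0$, then $z=s+m$ satisfies $ze^z=-e^\ell$, $\Re z\ge m$ and $|z|\le\beta$. Thus $z$ is not real and $|\Im z|<2\pi$, so $z=z_1$ or $z=\bar z_1$. Therefore the only zeros of $\Delta$ in $\Re s\ge0$ are $s_\pm=\sigma\pm i\omega$, and
$$\beta e^{-s_+}=-z_1,\qquad \Delta'(s_+)=1+z_1 .$$
We write $\langle F\rangle=(2\pi)^{-1}\int_\R F(i\tau)d\tau$.

\begin{lem}\label{int}
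$\langle\Re(1/\Delta)\rangle=\rho-3/2$ and $I:=\langle|\Delta|^{-2}\rangle\le0.12\rho$.
\end{lem}
\begin{pf}
Closing the contour in the right half-plane, we obtain $\langle\Re(1/\Delta)\rangle=1/2-2\Re(1+z_1)^{-1}=\rho-3/2$. On the imaginary axis, $|\Delta|^{-2}$ is the real part of
$$-\frac{s+m-\beta e^{-s}}{(s^2+\nu^2)\Delta(s)},$$
which is regular at $\pm i\nu$. Hence $I=4\Re\{z_1(1+z_1)^{-1}(s_+^2+\nu^2)^{-1}\}$. The argument of $z_1/(1+z_1)$ has tangent $\omega/(h+a^2)\le1/\omega$. With $Y=\nu^2-\omega^2+\sigma^2\ge17.5+\sigma^2$, it follows that
$$I/\rho\le2(Y+2\sigma)/(Y^2+\pi^2\sigma^2).$$
Finally, $Y^2+\pi^2\sigma^2-\frac{50}3(Y+2\sigma)\ge14.5-33.4\sigma+27.3\sigma^2>0$. $\Box$
\end{pf}

\begin{lem}\label{area}
Let $q,b,n,j$ be bounded continuous functions such that $j\ge0$ and
\begin{equation}\label{dom}
|q(t)|\le a(1-n(t))\exp\int_{t-1}^t(b-j).
\end{equation}
Let $y_1,y_2$ solve $y'(t)=-hy(t)-q(t)y(t-1)$, $t\ge0$, with initial functions in the unit ball of $C^1[-1,0]$. Set $w(t,s)=y_1(t)y_2(s)-y_2(t)y_1(s)$. Then, for $t\ge0$ and $s\in[t-1,t]$,
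$$|w(t,s)|\le C\exp\int_0^t\Big\{\rho\big[b-n+0.06(b^2+\beta^2n^2)+Xbn\big]-j\Big\},$$
where $C$ depends only on $h$ and on the bounds for $b,n,j$.
\end{lem}
\begin{pf}
We first use the positivity of the equation for $w$ (cf. \cite{MPN}). Let $\hat w$ be the analogous determinant for the solutions of
$$\hat y'(t)=-(h+b(t))\hat y(t)-a(1-n(t))\hat y(t-1)$$
with initial functions $\hat y_1=t$, $\hat y_2=1$. Then $\hat w(s,s)=0$, $\hat w(t,s)=t-s$ for $t\le0$, and
$$\partial_t\hat w(t,s)=-(h+b(t))\hat w(t,s)+a(1-n(t))\hat w(s,t-1),\qquad t>0 .$$
The function $W(t,s)=w(t,s)\exp(-\int_0^tb-\int_0^sb+\int_0^sj)$ solves the same equation, with $a(1-n(t))$ replaced by $q(t)\exp(-\int_{t-1}^tb+\int_{t-1}^sj)$. By (\ref{dom}), the modulus of this coefficient is at most $a(1-n(t))$. Also, $|W|\le C\hat w$ for $-1\le s\le t\le0$. Integrating both equations from $t=\max\{s,0\}$ and comparing successive approximations, we get $|W|\le C\hat w$ for all $t$.

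To estimate $\hat w$, set $v_i=e^{\sigma t}\hat y_i$. Extend $v_i$ linearly to $[-2,-1]$ and by zero to $t\le-2$, keeping it continuous. Put
$$\Pi(s)=\frac{(s-\sigma)^2+\omega^2}{(s+\sigma)^2+\omega^2}.$$
Then $\Pi/\Delta$ and $1-\Pi$ are the Laplace transforms of some $k_0,k_1\in L^2(\R_+)$. Let $f_i$, vanishing for $t<-2$, solve the Volterra equation
$$f_i-k_1*f_i=v_i'+mv_i+\beta v_i(\cdot-1).$$
Taking Laplace transforms, we find $v_i=k_0*f_i$. For $t>0$, the right-hand side equals $\beta n(t)v_i(t-1)-b(t)v_i(t)$. Therefore
\begin{equation}\label{rep}
f_i(t)=\int_0^\infty{\mathcal K}_t(\tau)f_i(t-\tau)d\tau,
\end{equation}
where ${\mathcal K}_t$ has the transform $1-\Pi+P\Pi/\Delta$, with $P(s)=\beta n(t)e^{-s}-b(t)$.

Let $f=(f_1,f_2)^T$ and ${\mathcal G}(t)={\rm Id}+\int_{-\infty}^tff^T$. By (\ref{rep}), $(\zeta^Tf(t))^2\le\|{\mathcal K}_t\|^2\,\zeta^T{\mathcal G}(t)\zeta$ for all $\zeta\in\R^2$. Hence
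$$(\ln\det{\mathcal G})'=f^T{\mathcal G}^{-1}f\le\|{\mathcal K}_t\|^2 .$$
Since $|v_1(t)v_2(s)-v_2(t)v_1(s)|\le\|k_0\|^2(\det{\mathcal G}(t))^{1/2}$, we conclude that
\begin{equation}\label{wk}
|w(t,s)|\le C\exp\int_0^t\big(2b-j-2\sigma+\tfrac12\|{\mathcal K}_\tau\|^2\big)d\tau .
\end{equation}
As $|\Pi|=1$ on the imaginary axis, Plancherel's theorem and residues give
\begin{eqnarray*}
\|{\mathcal K}_t\|^2&=&\langle|1-\Pi|^2\rangle+2\langle(\Pi-1)P/\Delta\rangle+\langle|P/\Delta|^2\rangle\\
&=&4\sigma-2\rho n-2(2-\rho)b+I[(b+mn)^2+\nu^2n^2]-(2\rho-3)bn .
\end{eqnarray*}
Here we used $\langle\Re(\beta e^{-s})|\Delta|^{-2}\rangle=\rho-3/2-mI$, which follows from Lemma \ref{int}. It remains to insert this in (\ref{wk}) and to use $I\le0.12\rho$. $\Box$
\end{pf}

\section{Global attractivity in Nicholson's equation}
In this section, $g(x)=xe^{K-x}$, $\Gamma=K-1>1$ and $h\le h_0$. We rescale time so that (\ref{dde}) becomes $x'=h(-x+g(x(t-1)))$. Set
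$$\delta=1/\Gamma,\quad\kappa=1-\delta,\quad\gamma=\delta/\kappa,\quad\alpha=h\Gamma,\quad \alpha_0=h_0\Gamma=\int_0^{\pi/2}\frac{ds}{1-\delta\sin s}.$$
The integral shows that, as functions of $\delta$, $\alpha_0$ is increasing and convex, $1/\alpha_0$ is concave, and $\kappa\alpha_0$ is decreasing. Moreover, $\alpha\le a$, with equality for $h=h_0$. In the variable $\xi=\kappa(K-x)$, the equation reads
\begin{equation}\label{xi}
\xi'(t)=-h\xi(t)-\alpha U(\xi(t-1)),\qquad U(\xi)=\kappa\delta(g(x)-K).
\end{equation}
We have $U(0)=0$ and
$$U'(\xi)=e^\xi(1-\chi(\xi)),\qquad\chi(\xi)=1-(1-\gamma\xi)e^{\gamma\xi}\ge0,$$
where $\chi$ increases with $\gamma$. We also put $D(\xi)=U(\xi)-\xi$.

Let $C^+$ be the set of positive functions in $C[-1,0]$. Every interval $[\epsilon,R]$ with $R\ge e^\Gamma=\max g$ and $0<\epsilon\le g(R)$ is invariant under $g$. So each orbit in $C^+$ has a compact $\omega$-limit set in $C^+$. Below, ${\mathcal M}\subset C^+$ is a compact invariant set.

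\begin{lem}\label{apr}
The solutions in ${\mathcal M}$ satisfy the following bounds.

(i) If $\Gamma\ge2$, then $-S\,U(0.9)\le\xi\le0.9$, where $S=1.59-\delta/4$.

(ii) If $\Gamma\le2$, then $\xi\le\Gamma-1$ (that is, $x\ge1$) and $|U(\xi)|\le U(\Gamma-1)$.
\end{lem}
\begin{pf}
Let $x_-\le x_+\le e^\Gamma$ be the extreme values of these solutions. We may assume $x_-<K$, since otherwise ${\mathcal M}=\{K\}$. We use the formula
\begin{equation}\label{voc}
x(t)=e^{-h}x(t-1)+h\int_0^1e^{-h\tau}g(x(t-1-\tau))d\tau .
\end{equation}
Suppose that $x(t)=x_-$, and put $x^*=x(t-1)$. Then $g(x^*)=x_-$, so $x^*>K$. As $xe^{ht}$ increases, $x(t-1-\tau)\in[x_-,x^*e^{h\tau}]$, and on this interval $g\ge g(x^*e^{h\tau})$. Hence (\ref{voc}) gives
$$x_-e^h(1-J(h))\ge x^*,\qquad J(h)=\int_0^{e^h-1}\frac{e^{-x^*v}}{1+v}\,dv .$$
The function $e^h(1-J(h))$ increases, and $(1+v)^{-1}\ge e^{-v}$. Thus, for every $\theta\in(0,e^{-h}]$,
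\begin{equation}\label{har}
x_-\ge\theta(x^*+1)(1-e^{-L}/x^*),\qquad L=(x^*+1)(1/\theta-1).
\end{equation}

(i) Here $\delta\le1/2$ and $h_0<1.21$. By concavity, $1/\alpha_0\ge0.636-0.447\delta$. Also, $h_0/(1-e^{-h_0})\ge1+h_0/2+0.08h_0^2$. Therefore
$$\frac1{\Gamma(1-e^{-h_0})}\ge0.636+0.053\delta+0.125\delta^2\ge\frac1S .$$
So we can take $\theta=1-S\delta\le e^{-1.46\delta}$ in (\ref{har}), and then $L\ge(1+2\delta)S/\theta\ge1.59+5.24\delta$. Let $M=\kappa(K-x_-)$ be the maximum of $\xi$. Since $|g'|\le\Gamma$ on $[K,\infty)$, we have $\kappa x^*\ge\kappa K+\delta M$. If $M\ge0.9$, then (\ref{har}) yields
\begin{eqnarray*}
0.9&\le&(1-\delta^2)S-\theta(1-0.1\delta)+\theta e^{-L}\\
&\le&0.59+1.44\delta-1.86\delta^2+0.204e^{-6.7\delta}.
\end{eqnarray*}
The last term is at most $0.204-0.58\delta$ for $\delta\le0.3$, and at most $0.028$ for $\delta\ge0.3$. The two resulting quadratics do not exceed $0.894$ and $0.897$, a contradiction.

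For the lower bound, note that $x(t-1)\le K$ when $x(t)=x_+$. So (\ref{voc}) gives $\kappa(x_+-K)\le\Gamma(1-e^{-h})U(0.9)\le S\,U(0.9)$.

(ii) Suppose that $x_-<1$. Then $x_+\ge x^*>\bar x$, where $\bar x=\bar x(\Gamma)>K$ solves $g(\bar x)=1$. If $\Gamma\ge1.7$, then $\bar x>4.11$, and (\ref{har}) with $\theta=0.2$ gives $x_->1$.

So let $\Gamma\le1.7$ and $\theta=e^{-h}$. By (\ref{voc}), $1>\theta\bar x+(1-\theta)g(x_+)$. By convexity, $g(x_+)\ge1-(1-1/\bar x)(x_+-\bar x)$. Together these give $\bar x<(1-\theta)x_+$. Since $x_+>\bar x>g(2)$, we have $x(t-1)<2$ when $x(t)=x_+$. Applying (\ref{voc}) at such a point, we obtain
$$\bar x(\Gamma)<F(\theta,\Gamma):=(1-\theta)^2e^\Gamma+2\theta(1-\theta).$$
The function $F$ decreases in $\theta$. For $\theta\le0.2$, the difference $F-\bar x$ increases in $\Gamma$, because $\bar x'<1.5$. The following table, in which $\theta_1\le e^{-h_0(\Gamma_1)}$, therefore gives a contradiction on each interval $(\Gamma_1,\Gamma_2]$.
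$$\begin{array}{c|ccccccc}
\Gamma_1&1&1.25&1.32&1.4&1.48&1.56&1.65\\
\Gamma_2&1.25&1.32&1.4&1.48&1.56&1.65&1.7\\
\theta_1&0&0.035&0.059&0.089&0.120&0.150&0.183\\ \hline
F(\theta_1,\Gamma_2)<&3.491&3.554&3.702&3.809&3.897&4.018&3.953\\
\bar x(\Gamma_2)>&3.503&3.601&3.711&3.820&3.928&4.048&4.114
\end{array}$$
Finally, $g(e^\Gamma)=\exp(2K-1-e^\Gamma)\ge2K-e^\Gamma$. Hence $|g-K|\le g(1)-K$ on $[1,e^\Gamma]$, which is the bound for $|U|$. $\Box$
\end{pf}

The next lemma is the central step.
\begin{lem}\label{key}
There are a constant $C$ and a continuous function $\Theta$, with $\Theta(0)=0$ and $\Theta>0$ at all other values taken by $\xi$ on ${\mathcal M}$, such that the following holds. For every solution in ${\mathcal M}$ and $q(t)=\alpha U'(\xi(t-1))$, the determinant $w$ of Lemma \ref{area} satisfies
$$|w(t,s)|\le C\exp\Big(-\rho\int_0^t\Theta(\xi)\Big).$$
\end{lem}
\begin{pf}
We write $f_1\preceq f_2$ if $\int_0^t(f_1-f_2)$ is bounded above uniformly in $t\ge0$ and in the solution, and $f_1\sim f_2$ if also $f_2\preceq f_1$. The functions $U,D,\chi$ are evaluated along $\xi$. Put $k=h+\alpha$ and
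$$({\mathcal R}f)(t)=\alpha\int_0^\infty e^{-k\tau}f(t-\tau)d\tau .$$
For bounded $f$ we have $f(\cdot-1)\sim f$, $f'\sim0$ and ${\mathcal R}f\sim f/(1+\delta)$.

Eq. (\ref{xi}) can be written as $\xi'+k\xi=\alpha[\xi-\xi(\cdot-1)-D(\cdot-1)]$. Hence
\begin{equation}\label{gauge}
\xi(t-1)=\int_{t-1}^tb-N(t),\quad b(t):=({\mathcal R}\xi)'(t-1),\quad N(t):=({\mathcal R}D)(t-2).
\end{equation}
In particular, $b\sim0$ and, by Lemma \ref{apr},
\begin{equation}\label{q}
0\le q(t)\le a\,[1-\chi(\xi(t-1))]\,e^{-N(t)}\exp\int_{t-1}^tb .
\end{equation}

To estimate $b^2$, let $b_1=b(\cdot+1)$. From $b_1=\alpha\xi-k{\mathcal R}\xi$ and $b_1'+kb_1=\alpha\xi'$, we get $b_1^2\sim\alpha b_1\xi\sim b_1\xi'/(1+\delta)$. Take a convex combination of these relations, with weights $\theta$ and $1-\theta$. Cauchy's inequality and $\xi\xi'\sim0$ then give
$$b^2\preceq\theta^2\alpha^2\xi^2+(1-\theta)^2(1+\delta)^{-2}\xi'^2 .$$
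Also, $\xi'^2\sim\alpha^2(U^2-\delta^2\xi^2)$ by (\ref{xi}). Choosing $\theta$ suitably, we find that
\begin{equation}\label{b}
b^2\preceq C_1\xi^2+C_2U^2\quad\mbox{if}\quad\alpha_0\le\sqrt{C_1+C_2\delta^2}+(1+\delta)\sqrt{C_2}.
\end{equation}

Suppose that $A>0.06$ and
\begin{equation}\label{AB}
B\ge0.06\beta^2+X^2/(4A-0.24).
\end{equation}
By Lemma \ref{area}, it suffices to find $n$ and $j\ge0$ satisfying (\ref{dom}) and
\begin{equation}\label{goal}
Ab^2-n+Bn^2-j/\rho\preceq-\Theta(\xi).
\end{equation}
On an interval $\Gamma\in[\Gamma_1,\Gamma_2]$, we check (\ref{AB}) by Lemma \ref{const}, using $h\le h_0(\Gamma_1)$ and $ae^h\le\Gamma_1h_0(\Gamma_1)e^{h_0(\Gamma_1)}$.

{\it Case I: $\Gamma\ge2$.} We can take $m_*=0.54$, $A=0.07$ and $B=1.68$. We use the following constants.
$$\begin{array}{c|cccccccc}
&C_1&C_2&C_3&\vartheta&\mu&\tau_-&\tau_+&s_0\\ \hline
\Gamma\ge2.5&0.45&1&0.07&0.15&0.6&0.5&0.7&2.33\\
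2\le\Gamma\le2.5&0.5&1.07&0.042&0.098&1&0.2&5/9&1.96
\end{array}$$
The condition in (\ref{b}) holds in both rows. Indeed, replace the first square root by its tangent at the right end of the $\delta$-interval. As $\alpha_0$ is convex, it is then enough to check both ends, and $\alpha_0<1.571,\ 2.163,\ 2.419$ for $\delta=0,\ 0.4,\ 0.5$. Furthermore, $k<3.03$, $\rho<1.515$ in the first row, and $k<3.63$, $\rho<1.55$ in the second. Thus
\begin{equation}\label{vt}
\vartheta\le k/(e^k-1),\qquad C_3\le\vartheta/((1+\delta)\rho).
\end{equation}

For $\gamma=0,\ 2/3,\ 1$ we have $U(0.9)=1.4596\ldots,\ 1.3112\ldots,\ 1.0648\ldots$, so Lemma \ref{apr} gives $-s_0\le\xi\le0.9$. We claim that
$$\tau_-\xi^2\le D(\xi)\le\tau_+\xi^2,\qquad0\le\xi\le0.9 .$$
Since $D$ decreases with $\gamma$, only the above three values of $\gamma$ matter. The function $D''=(1-\gamma(1+\gamma)\xi)e^{(1+\gamma)\xi}$ is unimodal, with $D''(0)=1$. So $D-\tau_-\xi^2$ is first convex and then concave, and the lower bounds follow from their validity at $\xi=0.9$. For $\gamma=0$, the ratio $D/\xi^2$ increases, which gives $\tau_+=0.7$. For $\gamma=2/3$, Taylor's series gives $D/\xi^2\le\frac12+\frac5{54}\xi-\frac{25}{648}\xi^2\le\frac59$, the omitted terms being negative. This proves the claim.

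For $\xi=-s<0$, we have $|U|\le1-e^{-s}$ and $D\ge s-1+e^{-s}$. Set $\tilde D=D$ for $\xi\ge0$, and $\tilde D=0.36\min\{\xi^2,1\}$ for $\xi<0$. Then $D\ge\tilde D\ge0$. In the second row, the function $r=-\ln(1-\chi)=-\gamma\xi-\ln(1-\gamma\xi)$ satisfies $r\ge0.4\tilde D$. Indeed, $r\ge2\xi^2/9$ for $\xi\ge0$, and $r\ge0.155\min\{\xi^2,1\}$ for $\xi<0$.

Now define
$$j=\vartheta N,\qquad N^*(t)=r(\xi(t-1))+N(t)-\int_{t-1}^tj,\qquad n=\min\Big\{1-e^{-N^*},\frac1{2B}\Big\}.$$
Then (\ref{q}) implies (\ref{dom}). Write $n-Bn^2=\Psi(N^*)$; the function $\Psi$ is concave and non-decreasing, with $\Psi(0)=0$. By (\ref{vt}), $N(t)-\int_{t-1}^tj$ is the convolution of $D$ with a non-negative, exponentially decaying kernel of mass $(1-\vartheta)/(1+\delta)\ge0.6$. So, in both rows, $N^*$ dominates an average of translates of $\mu\tilde D$. By Jensen's inequality, $\Psi(\mu\tilde D)\preceq\Psi(N^*)$. Hence (\ref{goal}) holds with
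$$\Theta=\Psi(\mu\tilde D)-E,\qquad E=0.07(C_1\xi^2+C_2U^2)-C_3D .$$

It remains to prove that $\Theta>0$ for $\xi\ne0$. For $\xi>0$, substitute $D=\tau\xi^2$, $U=\xi+\tau\xi^2$. Then $\Theta/\xi^2$ decreases in $\xi$ and is concave in $\tau$. So it suffices to take $\xi=0.9$ and $\tau=\tau_\pm$.

For $\xi=-s<0$, we have
$$E\le\bar E(s):=0.07\big(C_1s^2+C_2(1-e^{-s})^2\big)-C_3(s-1+e^{-s}),$$
and $\bar E$ increases. If $s\le1$, then $\bar E\le0.11s^2<s^2\Psi(0.36\mu)\le\Psi(\mu\tilde D)$. If $s\ge1$, it suffices to take $s=s_0$.

The six remaining comparisons are listed below. Each entry gives a lower bound for $\Psi$ and an upper bound for $E$.
$$\begin{array}{c|ccc}
&\xi=0.9,\ \tau=\tau_-&\xi=0.9,\ \tau=\tau_+&s=s_0\\ \hline
\Gamma\ge2.5&0.137>0.117&0.148>0.137&0.130>0.129\\
2\le\Gamma\le2.5&0.111>0.107&0.148>0.146&0.148>0.144
\end{array}$$

{\it Case II: $\Gamma=1+v$, $0<v\le1$.} Here $\gamma=1/v$ and $\xi\le v$. We apply (\ref{b}) with $C_1=0$ and $C_2=\alpha_0^2/(1+2\delta)^2$. By Lemma \ref{apr},
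$$C_2U^2\le V:=\big[vh_0(e^\Gamma-1-\Gamma)/(\Gamma+2)\big]^2,$$
and $V$ increases with $\Gamma$.

Now $D$ may be negative, but only for $\xi>0$. Let $D_-=\max\{-D,0\}$. On $[0,v]$, $D$ is first convex and then concave, so $D_-\le D_-(v)$. We have $D(v)=-\kappa\varphi(\Gamma)$, where $\varphi(\Gamma)=\Gamma+1-\int_0^1e^{\Gamma s}ds$. Note that $\varphi(1)=3-e$, $\varphi'(1)=0$, $\varphi''\le2-e$ and $\varphi(1.8)<0$. Hence $Q:=D_-(v)/(1+\delta)$ vanishes for $\Gamma\ge1.8$, and otherwise
$$Q\le\frac{v}{2+v}(0.282-0.359v^2)\le\min\{0.04,\ 0.141v\}.$$
We use the following constants.
$$\begin{array}{c|ccccc}
\Gamma&m_*&A&B&V\le&Q\le\\ \hline
{}[1.8,2]&0.84&0.07&1.79&1.77&0\\
{}[1.65,1.8]&1.15&0.075&1.92&0.98&0.04\\
{}[1.4,1.65]&2.01&0.09&2.35&0.6&0.04\\
{}[1.25,1.4]&3.34&0.12&3.12&0.23&0.04\\
(1,1.25]&\pi/\sqrt{2v}-0.85&0.12&0.94/v&0.72v&0.141v
\end{array}$$
In the last row, $h_0=(\pi-\arctan\sqrt{\Gamma^2-1})/\sqrt{\Gamma^2-1}\le m_*$, which gives $\beta^2\le10.6/v$ and $|X|\le0.12\pi/\sqrt{2v}$. In each row, (\ref{AB}) holds, $BQ\le0.133$, and
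\begin{equation}\label{sat}
AV+1.17Q<1/(4B).
\end{equation}

Take $j=0$ and $n=n_1-n_2$, where
$$n_1=\min\{\chi(\xi(t-1)),1/(2B)\},\qquad n_2=e^{N_-}-1,\qquad N_-=({\mathcal R}D_-)(t-2).$$
Again (\ref{q}) implies (\ref{dom}). Since $0\le N_-\le Q$, we have $n_2+Bn_2^2\le1.17N_-$. Also, $n^2\le n_1^2+n_2^2$ and $n_1-Bn_1^2\ge n_1/2$. Hence (\ref{goal}) holds with
$$\Theta=\min\{\chi/2,\ 1/(4B)\}-E,\qquad E=AC_2U^2+1.17D_-/(1+\delta).$$

In view of (\ref{sat}), it remains to show that $E<\chi/2$ for $\xi\ne0$. We have
$$\frac{(U^2)'}{\chi'}=2v^2\,\frac U\xi\,(1-\gamma\xi)e^\xi\le2v^2(1+\delta+\delta^2).$$
For $\xi>0$, this follows from $(1-\gamma\xi)e^\xi\le1$ and $U'\le e^v/\Gamma\le e/2$. For $\xi<0$, it follows from $U/\xi\le1$ and $\gamma|U|\le\delta+\delta^2$. Consequently, $AC_2U^2\le\frac78A(v\alpha_0)^2\chi$. As $v\alpha_0$ increases with $\Gamma$, this is at most $0.36\chi$ in the first row and at most $0.29\chi$ in the others.

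Finally, for $\xi>0$ we have $-D'\le\chi$, and $\chi/\xi^2$ increases. So $D_-\le v\chi/3$, and $1.17D_-/(1+\delta)\le0.201\chi$ for $\Gamma\le1.8$. Thus $E\le0.491\chi$ in all rows. $\Box$
\end{pf}

\noindent{\bf Proof of Theorem \ref{T2}.}
We show that every minimal set ${\mathcal M}\subset C^+$ attracts a neighborhood of itself. For ${\mathcal M}=\{K\}$ and $h<h_0$, this is linear stability. For $h=h_0$, the first Lyapunov coefficient at $K$ is negative, see \cite{BR} (its sign is also computed in Section 4). So $K$ is asymptotically stable by the center manifold theorem \cite{DGVW}.

Let ${\mathcal M}\ne\{K\}$. No solution in ${\mathcal M}$ is constant on an interval of length $1$, since it would then equal $K$. By compactness, $\max_{[t-1,t]}|x'|$ and $\int_{t-1}^t\Theta(\xi)$ are bounded below by a positive constant on ${\mathcal M}$. Let $\Phi_t$ be the semiflow, $x$ the solution through $\varphi\in{\mathcal M}$, and $y$ the solution of the variational equation with initial function $\psi$. Applying Lemma \ref{key} to $x'$ and $y$ from time $1$ on, we obtain, for some $\epsilon>0$,
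$$|x'(s)y(t)-y(s)x'(t)|\le Ce^{-\epsilon T}\|\psi\|,\qquad s,t\in[T-1,T].$$
Fix a large $T$ and choose $s$ maximizing $|x'(s)|$. Then
$$\|\Phi_T'(\varphi)\psi-\tau x'_T\|\le\|\psi\|/4,\qquad\tau=y(s)/x'(s)=O(\|\psi\|).$$
Therefore $\|\Phi_T(\varphi+\psi)-\Phi_{T+\tau}(\varphi)\|\le\|\psi\|/2$ for all small $\psi$, uniformly in $\varphi\in{\mathcal M}$. So, near ${\mathcal M}$, the map $\Phi_T$ halves the distance to ${\mathcal M}$, as required.

Every $\omega$-limit set contains a minimal set. Hence the basins of the minimal sets are open, pairwise disjoint, and cover the connected set $C^+$. It follows that the basin of $K$ is all of $C^+$. Finally, every nontrivial non-negative solution eventually enters $C^+$. $\Box$

\begin{rem}
The same argument proves Wright's conjecture without a computer. For $h=\delta=\gamma=0$ and $0<\alpha\le\pi/2$, Eq. (\ref{xi}) is Wright's equation $\xi'=-\alpha(e^{\xi(t-1)}-1)$, whose solutions are bounded. Here $\xi'\le\alpha$, and $\xi(t-1)=0$ at each extremum. So on compact invariant sets $\xi\le\alpha-1+e^{-\alpha}<0.9$ and $\xi\ge-\alpha(e^{0.9}-1)>-2.33$. The first row of Case I now applies. Local asymptotic stability for $\alpha=\pi/2$ follows from the supercriticality proved in \cite{CMP}.
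\end{rem}

\section{Existence and non-existence of fast travelling fronts}
We return to the original time and to a general $g$ satisfying {\bf(H)}. We use two known facts.
\begin{description}
\item[{\rm(a)}] \cite[Theorems 1.1 and 4.5]{TT} There is $\zeta_1>0$, depending only on $g$, such that for all $h>0$ and $c>2\sqrt{g'(0)-1}$, Eq. (\ref{twe}) with $g(u)=pue^{-u}$ has a positive solution $\phi\le\max g$ with $\phi(-\infty)=0$ and $\liminf_{t\to+\infty}\phi(t)\ge\zeta_1$.
\item[{\rm(b)}] (\cite{TTT}, see also \cite[Proposition 2]{IGT}) The profile of a front increases until it first reaches the value $K$.
\end{description}
A bounded solution of (\ref{twe}) is the convolution of $g(x(\cdot-h))$ with a probability density of total variation at most $2$. So $x\le\max g$, and $x',x''$ are bounded uniformly in $\varepsilon$. In particular, $x$ solves (\ref{dde}) up to an error $O(\varepsilon)$.

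Let $h$ be bounded and $\varepsilon\to0$. By Rouch\'e's theorem, one positive root of (\ref{char}) tends to $+\infty$. The other roots with $\Re z\ge-1$ remain bounded and converge to roots for $\varepsilon=0$. For $(h,\varepsilon)$ near $(h_0,0)$, let $\lambda(h,\varepsilon)$ be the root close to $i\Omega_0$, where $\Omega_0=\sqrt{\Gamma^2-1}$. Then $\partial_h\Re\lambda>0$, and (\ref{one}) is equivalent to $\Re\lambda\le0$. Set
$$G=-\frac{(1+i\Omega_0)^2}{\Gamma(1+2i\Omega_0)}=-\frac{1+3\Omega_0^2+2i\Omega_0^3}{\Gamma(1+4\Omega_0^2)},\qquad\Sigma=\frac{g'(K)g'''(K)}{g''(K)^2},$$
$$\Lambda=3-\Sigma-\frac2{1+\Gamma}-\frac1{1-G},\qquad{\mathcal L}=\Re\{(1+h_0\Gamma^2+i\Omega_0)\Lambda\}.$$
The next lemma is the usual Hopf computation, made uniform in $\varepsilon$.

\begin{lem}\label{hopf}
There are continuous functions $H(A,\varepsilon)$ and $\Omega(A,\varepsilon)$, defined for small $A,\varepsilon\ge0$, such that Eq. (\ref{twe}) with $h=H(A,\varepsilon)$ has a periodic solution equal to $K+A\cos\Omega t+o(A)$ in $C^1$. Moreover, $\Re\lambda(H(0,\varepsilon),\varepsilon)=0$ and
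$$H(A,0)=h_0+\frac{g''(K)^2}{8\Gamma^2\Omega_0^2}\,{\mathcal L}A^2+o(A^2).$$
\end{lem}
\begin{pf}
Write $g(K+y)=K-\Gamma f(y)$, with $f(y)=y+f_2y^2+f_3y^3+\dots$ For a $2\pi$-periodic $y$, the function $K+y(\Omega t)$ solves (\ref{twe}) if and only if the Fourier coefficients satisfy
$$y_k=G_k\,f(y)_k,\qquad G_k=-\Gamma e^{-ik\Omega h}/(1+ik\Omega+\varepsilon k^2\Omega^2).$$
At $(\Omega,h,\varepsilon)=(\Omega_0,h_0,0)$ we have $G_0=-\Gamma$, $G_1=1$, $G_2=G$, and $|G_k|<1$ for $k\ge2$. At this point,
\begin{equation}\label{dG}
d\ln G_1=-i\Omega_0\,dh-i\big(h_0+(1-i\Omega_0)\Gamma^{-2}\big)d\Omega
\end{equation}
is an isomorphism of $\R^2$ onto ${\mathbb C}$. Put $y=A(\cos t+\tilde y)$, where $\tilde y\in H^2$ has no first harmonic, and divide the equation by $A$. The sequences $kG_k$, $\partial_hG_k$, $\partial_\Omega G_k$ are bounded uniformly in $\varepsilon\ge0$. So the resulting map and its derivative in $(\tilde y,\Omega,h)$ are continuous, and the implicit function theorem applies with parameters $(A,\varepsilon)$.

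For $\varepsilon=0$, the harmonics $0$ and $2$ of $y$ are
$$\frac{f_2A^2}2\Big(\frac{-\Gamma}{1+\Gamma}+\Re\frac{Ge^{2it}}{1-G}\Big)+o(A^2).$$
Since $3f_3=2\Sigma f_2^2$, the equation for $k=1$ becomes $G_1=1+f_2^2\Lambda A^2/2+o(A^2)$. Solving (\ref{dG}) for $dh$ gives the expansion of $H$. $\Box$
\end{pf}

\begin{lem}\label{small}
Let ${\mathcal L}>0$ and $(h_n,\varepsilon_n)\to(h_0,0)$. Suppose that the corresponding equations (\ref{twe}) have solutions $x_n$ on $\R$ with $0<A_n:=\sup|x_n-K|\to0$. Then $\Re\lambda(h_n,\varepsilon_n)>0$ for large $n$.
\end{lem}
\begin{pf}
We omit the index $n$. Put $y=x-K$ and $F=g(K+y)-K+\Gamma y$. Decompose
$$T(z):=\frac{e^{-zh}}{1+z-\varepsilon z^2+\Gamma e^{-zh}}=\frac\varrho{z-\lambda}+\frac{\bar\varrho}{z-\bar\lambda}+\hat R(z).$$
In a fixed strip around the imaginary axis, $\hat R$ is analytic and uniformly $O((1+|z|)^{-1})$. So it is the transform of a kernel $R$ which converges in $L^1(\R)$ as $n\to\infty$.

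The equation for $y$ is $T^{-1}(d/dt)y=F$. Apply to it the Fourier multiplier $(z-\lambda)(z-\bar\lambda)T(z)$, which is analytic in the strip. This gives a second order ordinary differential equation for $y-R*F$, equivalent to
$$y=2\Re\zeta+R*F,\qquad\zeta'=\lambda\zeta+\varrho F .$$
Since $F=O(A^2)$, we have $\sup|\zeta|=A/2+o(A)$. Also, $\zeta(t-s)=e^{-i\Omega_0s}\zeta(t)+o(A)$, uniformly in $t$ and locally uniformly in $s$. Hence
$$R*F=g''(K)\big(\hat R(0)|\zeta|^2+\Re\{\hat R(2i\Omega_0)\zeta^2\}\big)+o(A^2).$$
Thus, up to a uniform error $o(A^3)$, $\zeta$ solves a planar cubic equation with convergent coefficients. Poincar\'e's polynomial change of variable $\tilde\zeta=\zeta+O(|\zeta|^2)$ reduces it to
$$\tilde\zeta'=\lambda\tilde\zeta-l|\tilde\zeta|^2\tilde\zeta+o(A^3),$$
where $l$ depends only on $g$. There is a sequence of times along which $|\tilde\zeta|^2$ tends to its supremum and $(|\tilde\zeta|^2)'$ tends to zero. Therefore
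$$\Re\lambda=(\Re l/4+o(1))A^2 .$$
This formula applies, in particular, to the periodic solutions of Lemma \ref{hopf} with $\varepsilon=0$. As ${\mathcal L}>0$, it follows that $\Re l>0$, which proves the lemma. $\Box$
\end{pf}

Next we show that a small periodic solution blocks fronts. The count of zeros below is an elementary instance of the method of \cite{MPS}. Let $x_0\in(0,x_M)$ be defined by $g(x_0)=K$.

\begin{lem}\label{block}
Assume that
\begin{equation}\label{F}
\max\{e^{-h_0}K,\ g(\max g)\}>x_0 .
\end{equation}
Let $(h_n,\varepsilon_n)\to(h_0,0)$, $\varepsilon_n>0$ and $(h_n-H(0,\varepsilon_n)){\mathcal L}>0$. Then, for large $n$, there is no front with parameters $(h_n,\varepsilon_n)$.
\end{lem}
\begin{pf}
By Lemma \ref{hopf} and the intermediate value theorem, $h_n=H(A_n,\varepsilon_n)$ for some positive $A_n\to0$. So there are periodic solutions $P_n\to K$ whose curves $(P_n,P_n')$ wind around $(K,0)$. Suppose that fronts $\phi_n$ exist along a subsequence.

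{\it Step 1.} Using (b), normalize $\phi_n$ to take the value $x_0$ first at $t=0$. A subsequence converges locally uniformly to a solution $\psi$ of (\ref{dde}). It is non-decreasing on $\R_-$, with $\psi(0)=x_0$ and hence $\psi(-\infty)=0$. For $t\in[0,h_0]$,
$$\psi(t)=\int_0^\infty e^{-s}g(\psi(t-h_0-s))ds<g(\psi(t-h_0))\le K .$$
So $\psi'>0$ and $\psi<K$ on $[0,h_0+2\tau]$, for some $\tau>0$. Thus, for large $n$,
\begin{equation}\label{below}
\phi_n(t)<\min P_n,\qquad t\le\tau+h_n .
\end{equation}

Choose $x_1>x_0$ smaller than $\psi(\tau)$, $x_M$ and the left-hand side of (\ref{F}). We claim that $\phi_n>x_1$ on $[\tau,\infty)$ for large $n$. Otherwise, let $t>\tau$ be the first point with $\phi_n(t)=x_1$. By (b), $t>\tau+h_n$. From $\phi_n'(t)\le0$ we get $g(\phi_n(t-h_n))\le x_1+o(1)$, and so $\phi_n(t-h_n)>K$. Hence $x_1\ge g(\max g)-o(1)$ and $x_1\ge e^{-h_0}K-o(1)$, a contradiction.

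{\it Step 2.} Fix a large $n$ and omit it. Let $P$ be any translate of the periodic solution, and $z=\phi-P$. By Step 1, $z<0$ on $(-\infty,\tau+h]$. Since $g(x_1)>K$, we also have
\begin{equation}\label{z}
\varepsilon z''-z'-z=q(t)z(t-h),\qquad q(t)>0,\quad t\ge\tau+h .
\end{equation}
We claim that $z$ has no double zero. Suppose that $t_*$ is the first one. The earlier zeros divide $(-\infty,t_*)$ into consecutive open intervals $J_0,J_1,\dots$, on which the sign of $z$ alternates.

For $i\ge1$, let $p_i$ maximize $|z|$ on $J_i$. By (\ref{z}), $z(p_i)z(p_i-h)<0$. It follows by induction that $p_i-h\in J_{i-1}$. Indeed, $p_{i+1}-h$ lies between $p_i-h$ and $p_{i+1}$, and its sign excludes $J_{i-1}$ and $J_{i+1}$. In particular, the zeros cannot accumulate. So there is a last interval $J_i$, and we may assume that $z>0$ on it.

Let $\lambda_-<0<\lambda_+$ be the roots of $\varepsilon z^2-z-1$. Then
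$$z(t)=\int_{t_*}^t\frac{e^{\lambda_+(t-s)}-e^{\lambda_-(t-s)}}{\varepsilon(\lambda_+-\lambda_-)}\,q(s)z(s-h)\,ds .$$
If $t_*-h\notin J_i$, then $i\ge1$ and $z(s-h)\le0$ on $[p_i,t_*]$. The formula gives $z(p_i)\le0$, which is false. If $t_*-h\in J_i$, the formula and the method of steps show that $z$ is positive and unbounded on $(t_*,\infty)$, which is also false. This proves the claim.

Since the translate was arbitrary, the curve $(\phi,\phi')$ never meets the closed curve $(P,P')$. By (\ref{below}), it starts in the unbounded component of the complement of that curve. So it cannot tend to $(K,0)$, a contradiction. $\Box$
\end{pf}

\noindent{\bf Proof of Theorem \ref{T1}.}
First we check that ${\mathcal L}>0$. For Nicholson's function, $\Sigma=1-(K-2)^{-2}<1$. Since $\Re G<0$, the number $1/(1-G)$ lies in the disc $|z-1/2|\le1/2$. With $Y=1+h_0\Gamma^2>\Gamma$, we obtain
$${\mathcal L}>\frac{2\Gamma Y}{1+\Gamma}-\frac{Y+\sqrt{Y^2+\Omega_0^2}}2\ge\frac{\Gamma-1}{\Gamma+1}Y-\frac{\Gamma^2-1}{4Y}>0 .$$

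Next we check (\ref{F}). If $\Gamma\ge3/2$, then $h_0/(1-e^{-h_0})<2.36<K$, that is, $g(e^{-h_0}K)>K$. If $\Gamma\le3/2$, then $g(\max g)>0.6>x_0$.

Suppose that the theorem is false. Then the equivalence fails along some sequence with $\varepsilon_n\to0$ and $h_n\to h_\infty\in[0,h_0]$. Passing to a subsequence, we have one of two cases.

In the first case, fronts exist and (\ref{one}) fails. Then $h_\infty=h_0$ and $h_n>H(0,\varepsilon_n)$, which contradicts Lemma \ref{block}.

In the second case, (\ref{one}) holds and there is no front. Then the solution given by (a) does not tend to $K$. A limit of its translates is a solution $x_n\not\equiv K$ on $\R$ with values in $[\zeta_1,\max g]$. Any sequence of translates of the $x_n$ has a subsequence converging to a solution of (\ref{dde}) on $\R$, with $h=h_\infty$ and values in the same interval. By Theorem \ref{T2} (trivially if $h_\infty=0$), $K$ attracts compact sets of positive data uniformly, so this solution equals $K$. Hence $A_n=\sup|x_n-K|\to0$.

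If $h_\infty=h_0$, this contradicts Lemma \ref{small}. If $h_\infty<h_0$, suitable translates of $(x_n-K)/A_n$ converge along a subsequence to a nonzero solution of $y'=-y-\Gamma y(t-h_\infty)$ bounded on $\R$. This is impossible, because that equation is exponentially stable. $\Box$

\section{Negative Schwarzian is not sufficient}
We finish with the proof of Theorem \ref{T3}. For the function $g$ given there,
$$1/g(x)=(1+s+s^2)x-(s+2s^2)+s^2/x .$$
So {\bf(H)} holds with $K=1$ and $\Gamma=1+s$, and
$$Sg=S(1/g)=-\frac{6s^2(1+s+s^2)}{((1+s+s^2)x^2-s^2)^2}<0,\qquad x\ne x_M .$$
As $s\to0$, we have $x_0\sim s^2$, $\max g\sim1/s$ and $g(\max g)\sim s$. Thus (\ref{F}) holds.

Since $Sg(1)=O(s^2)$ and $g''(1)\to2$, we get $\Sigma=3/2+O(s^2)$. From $\Omega_0^2=2s+s^2$, we get $\Re G=-1+3s+O(s^2)$ and $\Im G=O(s^{3/2})$. Therefore $\Im\Lambda=O(s^{3/2})$ and
$$\Re\Lambda=\frac32-\Big(1-\frac s2\Big)-\Big(\frac12+\frac{3s}4\Big)+O(s^2)=-\frac s4+O(s^2).$$
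Hence ${\mathcal L}<0$ for small $s$. Lemma \ref{hopf} with $\varepsilon=0$ now gives a non-constant periodic solution of (\ref{dde}) for every $h<h_0$ close to $h_0$.

Suppose that the statement about fronts is false. Then there are $h_n\to h_0$, $h_n<h_0$, each admitting fronts with arbitrarily small $\varepsilon$. We can choose such values $\varepsilon_n\to0$ with $H(0,\varepsilon_n)>h_n$. This contradicts Lemma \ref{block}. $\Box$

\begin{rem}
Only the first three derivatives at the equilibrium enter ${\mathcal L}$. So the same computation gives periodic solutions around the stable zero solution of $x'=-x+f(x(t-h))$ for
$$f(x)=-(1+s)(1+s^2)\int_0^x\frac{dv}{(1-v)^2+s^2}.$$
This $f$ is bounded and decreasing, with $Sf<0$ on all of $\R$, which is the setting of the conjecture in \cite{LTT}.
\end{rem}

\end{document}
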